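\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Rset}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\renewcommand{\AA}{\mathcal{A}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\est}{e_{\mathrm{st}}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HP}{HP}
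\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\qgr}{qgr}

\begin{document}
\title{A McKay correspondence for regular orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Traces and Poisson structures locate the points of the center of an order at which its representation theory changes, but they do not say how many irreducible representations lie over those points. We prove a closed formula for this number for all homologically homogeneous orders whose center and ramification divisor are locally conical. It is a stringy Euler number, corrected by the Brauer class of the order. In particular, all noncommutative crepant resolutions of a locally conical singularity have the same number of simple modules, in every dimension, and for toric singularities this number is the volume of the defining polytope, as conjectured by Van den Bergh. The proof rests on two results of independent interest. A homologically homogeneous order with a Poisson center is a Poisson trace order exactly when its ramification divisor is Poisson. The equivariant Serre functor of a smooth proper dg algebra with a circle action has constant determinant.
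\end{abstract}
\maketitle

\section{Introduction}
\subsection{Irreducible representations and the geometry of the center}
Let $R$ be a prime affine $\C$-algebra that is a finite module over its center $Z$, and let $X=\Spec Z$. For a closed point $x\in X$, denote by
\[
\nu_R(x)
\]
the number of irreducible representations of $R$ with central character $x$, up to isomorphism. There are two general tools for studying these representations.
\smallskip

(1) The reduced trace defines the {\em discriminant ideals}. Their zero loci record the sum of the squares of the dimensions of the irreducible representations over $x$ \cite{BY1}.

(2) A {\em Poisson order} structure makes the fiber algebras $R/\mm_xR$ constant along symplectic cores \cite{BG}.
\smallskip

Brown and Yakimov joined the two in the notion of a {\em Poisson trace order} \cite{BY2}. This stratifies $X$, but it does not determine what lies over a stratum. That question has been answered one family at a time, and the answers are geometric. For $\C[V]\rtimes G$ with $G\subset SL(V)$ finite, $\nu_R(0)$ is the stringy Euler number of $V/G$; this is Batyrev's form of the McKay correspondence \cite{Ba}. For regular blocks of quantum groups at suitable roots of unity it is the Euler characteristic of a Springer fiber \cite{Ta}, as it is for modular Lie algebras \cite{BMR}.

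The natural setting for a general statement is that of homologically homogeneous orders \cite{BH}, which we call {\em regular}. They include the quantized enveloping and function algebras at roots of unity, the PI Sklyanin algebras of dimensions 3 and 4, the symplectic reflection algebras at $t=0$, and all noncommutative crepant resolutions (NCCRs). Van den Bergh conjectured that all NCCRs of a given variety are derived equivalent \cite{V1}. This is known in dimension at most three \cite{IW}. In higher dimensions even the independence of $\nu_R(x)$ from the chosen NCCR has been open, for instance for toric singularities; see \cite{V2} and, for sums of rank one modules in a special case, \cite{To}.

\subsection{Statements of main results}
A regular order has a ramification index $e_D$ along each prime divisor $D\subset X$, a ramification divisor
\[
\Delta=\sum_D (1-1/e_D)D,
\]
and a Brauer class $\alpha\in\Br(\C(X))$. Choose a resolution $\pi:Y\to X$ and a simple normal crossing divisor $\bigcup E_i$ containing the exceptional locus and the preimage of $\Delta$. Write
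\[
\pi^*(K_X+\Delta)=K_Y+\sum(1-a_i)E_i .
\]
The $a_i$ are positive. For $y\in Y$ let $n(y)$ be the index of $\alpha$ over the fraction field of $\wh\OO_{Y,y}$.
\medskip

\noindent
{\bf Definition.} The pair $(X,\Delta)$ is {\em locally conical} if each completed local ring $\wh\OO_{X,x}$ is the completion of a positively graded algebra in which the components of $\Delta$ are homogeneous.
\medskip

Toric varieties, quotients of smooth affine varieties by reductive groups, normal quiver varieties and normalized nilpotent orbit closures are locally conical. Kaledin conjectured that all symplectic singularities are \cite{Ka1}. The condition involves only the center and $\Delta$; no grading of $R$ is assumed.
\medskip

\noindent
{\bf Theorem A.} {\em Let $R$ be a regular order such that $(X,\Delta)$ is locally conical. Then, for every $x\in X$,
\[
\nu_R(x)=\int_{\pi^{-1}(x)}\frac{d\chi(y)}{n(y)^2\prod_{i:\,y\in E_i}a_i},
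\]
where the integral is taken with respect to the Euler characteristic.}
\medskip

For $\alpha=0$ the right hand side is Batyrev's local stringy Euler number \cite{Ba}. A correction of stringy Euler numbers by a Brauer class was introduced by Borisov and Wang for Clifford algebras \cite{BW}. The comparison of NCCRs with stringy invariants is proposed in \cite{V2,DD}, and part (3) of the next result is the volume conjecture of \cite{V2}.
\medskip

\noindent
{\bf Corollary.} {\em Let $X$ be a locally conical Gorenstein affine variety of any dimension, and let $R=\End_Z(M)$ be an NCCR. The number of nonisomorphic indecomposable summands of $\wh M_x$ is the stringy Euler number of $X$ at $x$. So it does not depend on $M$, and it equals}
\begin{enumerate}
\item {\em $\chi(\pi^{-1}(x))$, if $X$ has a crepant resolution $\pi$;}
\item {\em the number of conjugacy classes of $G$, if $X=V/G$ with $G\subset SL(V)$ finite and $x=0$;}
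\item {\em the normalized volume of $\Pi$, if $X$ is the toric variety of the cone over a lattice polytope $\Pi$ and $x$ is its fixed point.}
\end{enumerate}
\medskip

The first step of the proof lifts the local gradings from $Z$ to $R$. It comes from our second theorem, which needs no conicality and characterizes the regular Poisson trace orders.
\medskip

\noindent
{\bf Theorem B.} {\em Let $R$ be a regular order. A derivation of $Z$ extends to $R$ if and only if it is tangent to every component of $\Delta$. Consequently, a Poisson bracket on $Z$ comes from a Poisson trace order $(R,Z,\partial,\tr_{\mathrm{red}})$ if and only if the components of $\Delta$ are Poisson subvarieties.}
\medskip

For a connected graded Gorenstein algebra, Orlov's theorem \cite{Or} relates the algebra to its noncommutative $\Proj$, and this suggests an induction on dimension. However, a grading lifted from $Z$ may have negative components, and we know of no way to remove them. The semiorthogonal decomposition behind Orlov's theorem is then unavailable. Our last theorem takes its place.
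\medskip

\noindent
{\bf Theorem C.} {\em Let $B$ be a smooth and proper dg algebra over $\C$ with an arbitrary additional $\Z$-grading. Let $\DD$ be the category of perfect graded $B$-modules, and let $t$ act on $\HH_*(\DD)$ by the grading shift. Then the Serre functor $S=-\otimes^L_BB^*$ satisfies
\[
\det S:=\prod_i\det\big(S\mid \HH_i(\DD)\otimes_{\C[t^{\pm1}]}\C(t)\big)^{(-1)^i}\in\C^\times .
\]}

For a projective manifold with a $\Gm$-action, this says that the weights of the canonical bundle on the fixed components, counted with their Euler characteristics, sum to zero. That case follows from the rigidity theorem of Atiyah and Hirzebruch \cite{AH}. Our proof uses the two-dimensional cobordism hypothesis \cite{Lu}, Kaledin's degeneration theorem \cite{Ka2,Ma}, and the fact that the modular discriminant has weight 12. The last ingredient is a framed form of the $1/12$ axiom of \cite{LS}, and our use of iterated traces follows \cite{BN}.

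We do not prove derived equivalences, and we do not know whether Theorem A holds without local conicality.

\subsection{Organization of the paper and notation}
Section \ref{s2} collects the properties of regular orders and proves Theorem B. Section \ref{s3} develops stringy Euler numbers with Brauer classes. Section \ref{s4} proves Theorem C. Section \ref{s5} shows that both sides of Theorem A obey the same recursion for graded orders, and Section \ref{s6} completes the proof. Section \ref{s7} contains the applications.
\medskip

\noindent
{\bf Notation:} The base field is $\C$, and points of varieties are closed points. The integral $\int\varphi\,d\chi$ of a constructible function is $\sum_c c\,\chi(\varphi^{-1}(c))$. It may be computed fiberwise along any morphism. Symbol algebras of degree $q$ are written $(f,g)_q$, for a fixed compatible choice of roots of unity.

\section{Regular orders and Poisson trace orders}\label{s2}
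In this section we recall the canonical cover of a regular order and use it to extend derivations from the center.

\subsection{Definitions}
\begin{definition}
A {\em regular order} of dimension $d$ is a prime affine algebra $R$ of global dimension $d$ that is a finite maximal Cohen--Macaulay (MCM) module over its center $Z$, where $\dim Z=d$.
\end{definition}

Write $K$ for the fraction field of $Z$ and $Q=R\otimes_ZK$, so that $\alpha=[Q]$. We use the following results of \cite{BH} and \cite[Theorem 1.1 and \S2]{SV}.
\begin{enumerate}
\item[(R1)] $Z$ is normal and has rational singularities.
\item[(R2)] $\omega_R=\Hom_Z(R,\omega_Z)$ is an invertible bimodule, and the localization $R_D$ at each prime divisor $D$ is hereditary.
\item[(R3)] An algebra of global dimension $d$ that is finite and MCM over an affine central subalgebra of pure dimension $d$ is a finite product of regular orders.
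\end{enumerate}
Over the strict henselization of $Z_D$, the order $R_D$ becomes a block triangular matrix order \cite[Theorem 39.14]{Re}. So its radical $J_D$ satisfies $J_D^{e_D}=\mm_DR_D$ for a unique $e_D\ge1$. The dual of $R_D$ for the reduced trace is $J_D^{1-e_D}$, and $R_D$ is Azumaya exactly when $e_D=1$. The numbers $e_D$ are unchanged by \'etale base change and by completion.

Fix a rational top form $\theta$ on $X$, and put $K_X=\dv\theta$. The reduced trace identifies $\omega_R$ with $I\theta$ for an invertible fractional ideal $I\subset Q$, and
\begin{equation}\label{eI}
I_D=J_D^{-e_Dc_D},\quad\text{where } K_X+\Delta=\sum c_DD .
\end{equation}
Invertible ideals are reflexive, so they are determined by these localizations.

\subsection{The canonical cover}
The following construction is from \cite{SV}, and its consequence for $(X,\Delta)$ is due to Ingalls and Yasuda \cite{IY}. We include the short argument.

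\begin{proposition}\label{pcover}
The pair $(X,\Delta)$ is Kawamata log terminal (klt). Locally on $X$, the order $R$ is the degree zero part of a $\Z/N$-graded regular order $\Gamma$ that is Azumaya in codimension one. The center $Z'$ of $\Gamma$ has canonical singularities, and it is \'etale over $Z$ in codimension one outside $\Delta$.
\end{proposition}
\begin{proof}
Complete at $x\in X$. Tensoring with $\wh I$ permutes the finitely many indecomposable projective $\wh R$-modules. So $\wh I^{\,m}=\wh Ru$ for some unit $u$ of the quotient ring and some $m>0$ divisible by all $e_D$. By \eqref{eI}, the divisor of the reduced norm of $u$ is a nonzero multiple of $K_X+\Delta$. Thus $K_X+\Delta$ is $\Q$-Cartier.

Let $N$ be its index at $x$, and shrink $X$ so that $N(K_X+\Delta)=\dv h$. Put $K'=K(w)$ with $w^N=h$. Since $I^Nh=R$, the sum
\[
\Gamma=\bigoplus_{i=0}^{N-1}I^iw^i\subset Q\otimes_KK'
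\]
is a strongly $\Z/N$-graded order. It is therefore MCM of global dimension $d$. Its center $Z'$ is the normalization of $Z$ in $K'$, and it ramifies only where $c_D\notin\Z$. We have
\[
\omega_\Gamma=\Hom_Z(\Gamma,\omega_Z)=\Gamma w^{-1}\theta .
\]
Apply \eqref{eI} to $\Gamma$. It gives $K_{X'}+\Delta_\Gamma=\dv w$ on $X'=\Spec Z'$, so $\Delta_\Gamma=0$. Hence $K_{X'}$ is Cartier and is the pullback of $K_X+\Delta$. By (R1) and \cite[Corollary 5.24]{KM}, $X'$ is canonical. So $(X,\Delta)$ is klt by \cite[Proposition 5.20]{KM}.
\end{proof}

\subsection{Extension of derivations}
We now prove Theorem B. The argument is modelled on the fact that rigid modules over the completion of a graded ring are gradable \cite[\S6]{KMV}.

\begin{proof}[Proof of Theorem B]
Every derivation of $R$ preserves $Z$, commutes with the reduced trace and preserves the modified discriminant ideals \cite[\S\S2--3]{BY2}. The top one vanishes along $D$ exactly when $e_D>1$. In characteristic zero, a derivation that preserves an ideal preserves its minimal primes. So tangency to $\Delta$ is necessary.

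Conversely, let $\xi\in\Der(Z)$ be tangent to $\Delta$. The map $\Der(R)\to\Der(Z)$ is a map of finite $Z$-modules, so we may work locally and use Proposition \ref{pcover}. The cover $X'\to X$ is tamely ramified, and only along $\Delta$. Hence $\xi$ lifts to a $\mu_N$-invariant derivation of $Z'$. If this extends to $\Gamma$, we average the extension over $\mu_N$ and restrict it to $R$. So we may assume that $\Delta=0$.

We claim that $\xi$ extends at every prime of height at most two. Outside a closed set of codimension three, the klt variety $X$ is \'etale locally $V/G$, where $V$ is smooth and the finite group $G$ acts freely in codimension one \cite[Proposition 9.3]{GKKP}. Let $\mathcal B$ be the reflexive hull of the pullback of $R$ to $V$. It is a $G$-equivariant algebra with $\mathcal B^G=R$, and it is Azumaya in codimension one. Over a prime of height at most two, $\mathcal B$ is locally free. It is then Azumaya, because the determinant of $\mathcal B\otimes\mathcal B^{\rm op}\to\End\mathcal B$ is a unit in codimension one. The derivation $\xi$ lifts to $V$, and every derivation of the center of an Azumaya algebra extends to the algebra. Averaging over $G$ proves the claim.

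Thus the local extensions of $\xi$ form a torsor under $\Der_Z(R)$ on an open set $U$ whose complement has codimension at least three. Put $R^0=\ker\tr_{\rm red}$. The map $\mathrm{ad}:R^0\to\Der_Z(R)$ is an isomorphism, since both modules are reflexive and $R$ is Azumaya in codimension one. As a summand of $R$, the module $R^0$ is MCM, so $H^1(U,R^0)=0$. Hence $\xi$ extends to $H^0(U,R)=R$.

For the last statement, apply this to the Hamiltonian derivations $\{z,-\}$, with $z$ running through a linear basis of $Z$. Compatibility with the trace is \cite[Theorem A]{BY2}.
\end{proof}

\section{Stringy Euler numbers with Brauer classes}\label{s3}
In this section we show that the right hand side of Theorem A is intrinsic, and we compute it for toric germs.

\subsection{Definitions}
Let $(X,\Delta)$ be a klt pair of dimension $d$, with $\Delta$ not necessarily effective, and let $\alpha\in\Br(\C(X))$. A {\em log resolution} is a projective resolution $\pi:Y\to X$ together with a simple normal crossing divisor $\bigcup E_i$ containing the exceptional locus, the preimage of $\Delta$ and the ramification of $\alpha$. With $a_i$ and $n(y)$ as in the introduction, put
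\[
w_Y(y)=n(y)^{-2}\prod_{i:\,y\in E_i}a_i^{-1},\qquad \est(X,\Delta,\alpha;x)=\int_{\pi^{-1}(x)}w_Y\,d\chi .
\]
The same definition applies to the spectrum of a completed local ring of $X$. Adding components with $a_i=1$ does not change $w_Y$.

Let $L$ be a lattice of rank $d$, and write $y^m$ for the monomial attached to $m\in L^\vee$. An alternating form $\beta:L\times L\to\Q/\Z$ defines a {\em monomial} Brauer class $[\beta]$, additively in $\beta$, by the rule $[(m\wedge m')/q]=(y^m,y^{m'})_q$. Let $L_\beta\subseteq L$ be the radical of $\beta$.

We use two standard facts about the fraction field of $\C[[y_1,\dots,y_d]]$, with $L=\Z^d$. First, by purity, every Brauer class that is unramified outside the coordinate hyperplanes is $[\beta]$ for a unique $\beta$. The entries of $\beta$ are the second residues of the class. Second,
\begin{equation}\label{eindex}
\operatorname{index}([\beta])^2=[L:L_\beta].
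\end{equation}
Indeed, in a basis that puts $\beta$ in symplectic normal form, $[\beta]$ is a tensor product of symbol algebras in independent monomials. This product is a division algebra over the field of iterated Laurent series.

Second residues are locally constant along the strata of $\bigcup E_i$. So $w_Y$ is constructible.

\subsection{Toric germs and independence of the resolution}
\begin{proposition}\label{pst}
\begin{enumerate}
\item The number $\est(X,\Delta,\alpha;x)$ is independent of the log resolution. It depends only on $\wh\OO_{X,x}$ and the pullbacks of $\Delta$ and $\alpha$.
\item If $\rho:X'\to X$ is projective and birational and $K_{X'}+\Delta'=\rho^*(K_X+\Delta)$, then
\[
\est(X,\Delta,\alpha;x)=\int_{\rho^{-1}(x)}\est(X',\Delta',\alpha;x')\,d\chi(x').
\]
\item Suppose that $(X,\Delta)$ is formally toric at $x$, with a full-dimensional cone $\sigma\subset L_\Rset$ and linear log discrepancy function $A$, and that $\alpha=[\beta]$. Then
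\[
\est(X,\Delta,\alpha;x)=\Vol_{L_\beta}\{v\in\sigma: A(v)\le1\},
\]
where the volume is normalized so that a unimodular simplex of $L_\beta$ has volume one.
\end{enumerate}
\end{proposition}
\begin{proof}
We first compute the integral in (3) on a toric resolution. The function $w_Y$ is constant on torus orbits, so only the fixed points contribute. By \eqref{eindex}, the fixed point of a unimodular cone $\langle v_1,\dots,v_d\rangle$ contributes
\[
\frac1{[L:L_\beta]\prod A(v_i)} .
\]
This is the volume of the part of that cone where $A\le1$. These volumes add up to the stated one.

The blow-up of a regular center that has normal crossings with the boundary is toric in formal coordinates. The computation above, applied to the standard cone, shows that the fiberwise integral of the new function $w$ is the old one. By weak factorization for excellent $\Q$-schemes \cite{AT}, any two log resolutions of $\Spec\wh\OO_{X,x}$ are connected by such blow-ups and their inverses. A log resolution of $X$ pulls back to one of $\Spec\wh\OO_{X,x}$. This proves (1) and (3). For (2), use a common log resolution and integrate fiberwise.
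\end{proof}

For a regular order $R$ we write $e_R(x)=\est(X,\Delta,\alpha;x)$. Theorem A asserts that $\nu_R=e_R$.

\section{Circle actions on smooth proper algebras}\label{s4}
In this section we prove Theorem C. Put $O=\C[t^{\pm1}]$. We call the additional degrees of $B$ {\em weights}.

\subsection{Twisted Hochschild homology}
Let $H(B)$ be the Hochschild complex of the $O$-algebra $B\otimes O$, twisted by the automorphism that acts on weight $w$ by $t^w$. Since $B$ is smooth and proper, $H(B)$ is a perfect complex over $O$. It is the direct sum of its weight components.

The twisting automorphism acts trivially on twisted Hochschild homology. So the homology of the component of weight $w$ is killed by $t^w-1$. The component of weight zero is the Hochschild complex of the category with objects $n\in\Z$ and morphism spaces $B_{m-n}$, where $t^n$ records the initial object of a cyclic chain. Hence it computes $\HH_*(\DD)$.

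It follows that $\det S$ is the determinant of an automorphism of the perfect complex $H(B)$. In particular $\det S=ct^m$ with $c\in\C^\times$, and we must show that $m=0$.

\subsection{Framed field theories}
Let $\mathcal S$ be a symmetric monoidal $(\infty,2)$-category, and let $\mathcal S^{\rm fd}$ be its space of fully dualizable objects. We use the cobordism hypothesis in dimension two, in the following form \cite[\S2.4 and \S4.2]{Lu}.
\begin{enumerate}
\item[(F1)] For a space $\mathcal Y$, maps $\mathcal Y\to\mathcal S^{\rm fd}$ are equivalent to symmetric monoidal functors $F$ to $\mathcal S$ from the $(\infty,2)$-category of framed bordisms equipped with a map to $\mathcal Y$.
\item[(F2)] Rotation of the framings defines an action of $SO(2)$ on $\mathcal S^{\rm fd}$, natural in $\mathcal S$. The orbit of an object is the loop given by its Serre automorphism.
\end{enumerate}
Since $F$ is symmetric monoidal, its value on a mapping torus is the trace of the monodromy.

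We apply this to Morita categories of dg algebras. A smooth proper algebra is fully dualizable, and its Serre automorphism is the bimodule $B^*$, up to the choice of orientation of $SO(2)$. Both statements hold in the graded setting too, because perfectness of a graded module can be tested after forgetting the grading. The value of $F$ on a circle with the product framing is the Hochschild complex twisted by the monodromy. When the monodromy is trivial, the rotations of the circle give Connes' circle action \cite[\S2]{HSS}.

\subsection{Constancy of the determinant}
\begin{proof}[Proof of Theorem C]
Let $k=\C\oplus\C\eta$ be the trivial square zero extension with $\eta$ in homological degree one. Then $\pi_1\Gm(k)=\C\eta$, and the higher homotopy groups of $\Gm(k)$ vanish. Choose a map
\[
\mathcal Y=K(\Z,2)\longrightarrow B\Gm(k)
\]
that sends the generator of $\pi_2$ to $\eta$. A point of $B\Gm(k)$ gives a symmetric monoidal functor from graded complexes to $k$-modules. So $B$ defines a $\mathcal Y$-family of fully dualizable $k$-algebras, and hence a field theory $F$ as in (F1).

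Let $\mathcal M$ be the component of the moduli space of closed framed surfaces with a map to $\mathcal Y$ that contains a torus $T$ with a translation invariant framing and a line bundle of degree one. The theory $F$ maps $\mathcal M$ to the underlying space of $k$. It therefore gives a homomorphism
\[
\varphi:\pi_1(\mathcal M)\longrightarrow\pi_1(k)=\C\eta .
\]
We compare the values of $\varphi$ on two loops. The loop $r$ rotates the framing of $T$ through $2\pi$. The loop $b$ consists of the tori $\C/(\Z+\Z(i+s))$, $0\le s\le1$.
\smallskip

{\em Step 1: $\varphi(r)=\pm12\varphi(b)$.} The group $\mathrm{Diff}^+(T)$ is homotopy equivalent to $T\rtimes SL_2(\Z)$. The space of framings in our homotopy class is homotopy equivalent to $GL_2^+(\Rset)$. So $\mathcal M$ fibers over the space $\mathcal L$ of lattices in $\C$, and the fiber is the homotopy quotient of $\Map(T,\mathcal Y)_{\deg1}$ by translations.

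The translation action induces a map $H_1(T,\Z)\to\pi_1\Map(T,\mathcal Y)_{\deg 1}=H^1(T,\Z)$. This map is Poincar\'e duality, so the fiber is simply connected. Thus $\pi_1\mathcal M=\pi_1\mathcal L$, the braid group on three strands. Its abelianization is $\Z$, detected by the winding number of the modular discriminant. The discriminant has weight 12 and a simple zero at the cusp. So its winding numbers along $r$ and $b$ are $\pm12$ and $\pm1$.
\smallskip

{\em Step 2: $\varphi(r)=\pm m\eta$.} Let $z$ be the generating loop in $\Omega\mathcal Y$. We also view it as a loop in $\Gm(k)=\Map(O,k)$ based at $t=1$. For a perfect $O$-complex $V$, it induces an automorphism of $V\otimes_Ok$, whose trace we denote by $c(V)$. The torus $T$ with its line bundle is the mapping torus of $z$. Hence
\[
F(T)=c(H(B)),
\]
naturally in the graded fully dualizable algebra $B$. By (F2), $\varphi(r)$ is, up to sign, the image under $c$ of the loop at $H(B)$ given by $S$.

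Traces are additive \cite{HSS}, so $c$ factors through the $K$-theory space of $O$. On fundamental groups it therefore factors through the determinant $K_1(O)=O^\times$. Taking $V=O$ shows that it sends a unit $u(t)$ to $\pm(u'/u)(1)\,\eta$. For $u=ct^m$ this is $\pm m\eta$.
\smallskip

{\em Step 3: $\varphi(b)=0$.} Let $\rho_s$ be the rotation of the circle through $2\pi s$, the circle being mapped constantly to $\mathcal Y$. The loop $b$ is the family of mapping tori of $z\circ\rho_s$. So $\varphi(b)$ is represented by
\[
s\longmapsto\tr\big(F(z)\circ F(\rho_s)\big).
\]
The loop $F(\rho_s)$ is obtained by extension of scalars from the circle action on the Hochschild complex of $B$ over $\C$. Over a field, the homotopy class of this loop of automorphisms is determined by the induced operator $\HH_*(B)\to\HH_{*+1}(B)$, which is Connes' differential. For a smooth proper dg algebra in characteristic zero, the Hochschild-to-cyclic spectral sequence degenerates \cite{Ka2,Ma}. So the operator is zero, and the loop is null-homotopic.
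\smallskip

The three steps give $m=0$.
\end{proof}

\section{A recursion for graded orders}\label{s5}
In this section $R$ is a $\Z$-graded regular order of dimension $d\ge1$ whose center is positively graded, that is, $Z=\bigoplus_{i\ge0}Z_i$ with $Z_0=\C$. We allow $R_{<0}\ne0$. We express both $\nu_R$ and $e_R$ at the vertex $0\in X$ through orders of dimension $d-1$.

\subsection{The projectivized order}
Let $q$ be the greatest common divisor of the degrees of $Z$. Put $P=\Proj Z$ and $K_0=\C(P)$, and choose a homogeneous $s\in K$ of degree $q$. By \cite{De},
\[
Z=\bigoplus_{i\ge0}H^0(P,\lfloor iH\rfloor)s^i
\]
for an ample $\Q$-Cartier $\Q$-divisor $H$. Each prime divisor $E\subset P$ corresponds to a homogeneous prime divisor $D\subset X$. Let $k_E$ be the denominator of the coefficient of $E$ in $H$. It is the ramification index of $D$ over $E$, and also the order of the generic stabilizer of $D$ in $\Gm/\mu_q$.

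For $N$ sufficiently divisible, the module $\OO(N(K_X+\Delta))$ is generated by a homogeneous form
\[
\Omega=s^{Na/q}\,\vartheta\wedge(ds/s)^{\otimes N},
\]
where $\vartheta$ is a rational $N$-canonical form on $P$. This defines $a\in\Q$. By \eqref{eI}, the bimodule $\omega_R^{\otimes N}$ is free on a central element of degree $Na$.

Put $\Delta_P=-\frac1N\dv\vartheta-\frac aqH$. Then $K_P+\Delta_P$ is $\Q$-Cartier. Let $E$ be any divisor over $P$, and let $h_E$ be its coefficient in the pullback of $H$. Extend its valuation monomially to a valuation $v_E$ of $K=K_0(s)$, with $v_E(s)=h_E$. Let $v_0$ be the $s$-adic valuation. Reading off log discrepancies $A$ from $\Omega$ gives
\begin{equation}\label{edisc}
A_{X,\Delta}(v_0)=a/q,\qquad A_{X,\Delta}(v_E)=A_{P,\Delta_P}(E).
\end{equation}
For $E\subset P$ the valuation of $D$ is $k_Ev_E$. So $E$ has coefficient $1-1/(k_Ee_D)$ in $\Delta_P$.

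Choose $M$ such that the $M$-th Veronese subring of $Z$ is generated by $Z_M$. Define a coherent sheaf of algebras $\AA$ on $P$ by the matrix rings
\[
\AA(\{f\ne0\})=\big((R_f)_{i-j}\big)_{0\le i,j<M},\qquad f\in Z_M .
\]
Coherent $\AA$-modules form the category $\qgr R$ of finitely generated graded $R$-modules modulo finite dimensional ones. Let $P'\to P$ be the spectrum of the center of $\AA$.

\begin{lemma}\label{lproj}
\begin{enumerate}
\item $\AA(\{f\ne0\})$ is a finite product of regular orders of dimension $d-1$.
\item There are $\alpha_0\in\Br(K_0)$ and $g\in K_0^\times$ such that $\alpha=\alpha_0+(g,s)_q$, the scheme $P'$ is the normalization of $P$ in $K_0[u]/(u^q-g)$, and the Brauer class of $\AA$ is the pullback of $\alpha_0$.
\item The divisor $K_{P'}+\Delta_\AA$ is the pullback of $K_P+\Delta_P$. Outside $\Delta_P$, the map $P'\to P$ is \'etale in codimension one and $\Delta_\AA$ vanishes.
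\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $R_1=R/(f-1)$. The finite \'etale extension $R_f[u]/(u^M-f)$ of $R_f$ is isomorphic to $R_1[u^{\pm1}]$. So $R_1$ is MCM of global dimension $d-1$. The same holds for $\AA(\{f\neq0\})\cong R_1\rtimes\mu_M$, and (R3) applies.

(2) The algebra $R\otimes_ZK_0[s^{\pm1}]$ is Azumaya. Its quotient $Q_1$ by $s-1$ is a $\Z/q$-graded central simple $K_0$-algebra; put $\alpha_0=[Q_1]$. By the Skolem--Noether theorem, a generator of $\mu_q$ acts on $Q_1$ as conjugation by some $c$, and $g=c^q$ lies in $K_0^\times$. The generic fiber of $\AA$ is Morita equivalent to
\[
Q_1\rtimes\mu_q\cong Q_1\otimes K_0[u]/(u^q-g).
\]
The algebra $Q$ is the twist of $Q_1\otimes_{K_0}K$ along $K(s^{1/q})/K$ by conjugation by $c$. So $\alpha=\alpha_0\pm(g,s)_q$. Replacing $g$ by $g^{-1}$ if necessary gives the claim.

(3) Localize at $E\subset P$, and let $J$ be the graded radical of $R$ there. Then $J^{k_Ee_D}$ is generated by a uniformizer of $E$. The ideal $J$ corresponds to the radical of $\AA$. So if $E'\subset P'$ has ramification index $r$ over $E$, then $re_{E'}=k_Ee_D$. This gives both assertions.
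\end{proof}

\subsection{The recursion for irreducible representations}
\begin{proposition}\label{pnu}
We have $a\,\nu_R(0)=\int_{P'}\nu_\AA\,d\chi$.
\end{proposition}

We first compute two Euler characteristics. Hochschild homology of an abelian category below means that of its bounded derived dg category.

\begin{lemma}\label{lHH}
\begin{enumerate}
\item $\chi(\HH_*(\qgr R))=\int_{P'}\nu_\AA\,d\chi$.
\item The Hochschild homology of the category $\operatorname{gr}R$ of finitely generated graded $R$-modules has Euler characteristic $\nu_R(0)$ after extension of scalars from $O$ to $\C(t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The category $D^b(\operatorname{coh}\AA)$ is smooth by \cite{ELS}. It consists of perfect complexes, so it is also proper. Thus $\HH_*$ is finite dimensional and has the same Euler characteristic as $\HP_*$. By the Mayer--Vietoris sequence, it suffices to prove that $\chi(\HP_*(\Lambda))=\int\nu_\Lambda\,d\chi$ for an algebra $\Lambda$ finite over an affine center. By \cite{KNS}, the set of irreducible representations of $\Lambda$ is a finite disjoint union of varieties $X_p\setminus Y_p$, with $X_p$ affine and finite over the center and $Y_p$ closed, and there is a spectral sequence from the groups $H^*(X_p,Y_p)$ to $\HP_*(\Lambda)$. Taking Euler characteristics gives the formula.

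(2) Put $\nu=\nu_R(0)$. The simple modules over the vertex are gradable, and they correspond to primitive idempotents $\epsilon_1,\dots,\epsilon_\nu\in R_0$. The minimal graded bimodule resolution of $R$ has terms
\begin{equation}\label{eres}
\bigoplus_{i,j}R\epsilon_i\otimes V^p_{ij}\otimes\epsilon_jR,\qquad0\le p\le d,
\end{equation}
where the $V^p_{ij}$ are the finite dimensional groups $\operatorname{Tor}_p$ between these simple modules. Let $\mathsf D_{ij}$ be the alternating sum over $p$ of the Hilbert series of $V^p_{ij}$, and let $\mathsf H_{ij}$ be the Hilbert series of $\epsilon_iR\epsilon_j$. Tensoring \eqref{eres} with the simple modules gives $\mathsf{DH}=1$.

The same resolution computes $\HH_*(\operatorname{gr}R)$ by a complex with terms $\bigoplus_{i,j}(V^p_{ij}\otimes\epsilon_jR\epsilon_i)_0\otimes O$. Its Euler characteristic is the constant term of $\tr(\mathsf{DH})=\nu$.
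\end{proof}

\begin{proof}[Proof of Proposition \ref{pnu}]
Adjoin a central variable $x$. Give $R_i$ bidegree $(i,0)$ and $x$ bidegree $(1,1)$. Let $\langle i,j\rangle$ be the shift that raises bidegrees by $(i,j)$. Let $\DD$ be the bounded derived category of finitely generated bigraded $R[x]$-modules modulo finite dimensional ones, and put $t=\langle0,1\rangle$.

Forgetting the second degree gives $D^b(\qgr R[x])$, which is smooth and proper as in Lemma \ref{lHH}. The Koszul complex of a homogeneous system of parameters of $Z[x]$ shows that a finite sum $G$ of objects $R[x]\langle i,0\rangle$ generates this category, and that the $t^jG$ generate $\DD$. So $\DD$ is the category of perfect graded modules over the smooth proper algebra $B=\bigoplus_j\operatorname{RHom}(G,t^jG)$, and Theorem C applies.

Serre duality over a graded Noether normalization of $Z[x]$ gives $S=\omega_{R[x]}\otimes_{R[x]}-\,[d]$. Hence
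\begin{equation}\label{eS}
S^N\cong\langle Na+N,\,N\rangle[Nd].
\end{equation}

Let $\DD_\infty\subset\DD$ consist of the objects whose cohomology is killed by a power of $x$. The quotient $\DD/\DD_\infty$ is $D^b(\operatorname{gr}R)$. By the localization theorem \cite{Ke}, $\det S^N$ is the product of the determinants of the functor \eqref{eS} on $\DD_\infty$ and on the quotient.

The category $\DD_\infty$ is generated by copies of $D^b(\qgr R)$ placed in second degree $j$, for $j\in\Z$. The resolution of $R$ by $x:R[x]\langle1,1\rangle\to R[x]$ shows that each copy is a full subcategory, and that the only other morphisms go between adjacent copies, in one direction. So the copies form a semiorthogonal decomposition, and
\[
\HH_*(\DD_\infty)=\HH_*(\qgr R)\otimes O .
\]
Here \eqref{eS} acts as $t^N$ times an operator that does not depend on $t$.

On the quotient, multiplication by $x$ trivializes $\langle1,1\rangle$. So \eqref{eS} acts there by the scalar $\pm t^{-Na}$. By Lemma \ref{lHH}, $\det S^N$ is a constant multiple of $t$ to the power
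\[
N\Big(\int_{P'}\nu_\AA\,d\chi-a\,\nu_R(0)\Big).
\]
This exponent vanishes by Theorem C.
\end{proof}

\subsection{The recursion for stringy Euler numbers}
\begin{proposition}\label{pe}
We have $a\,e_R(0)=\int_{P'}e_\AA\,d\chi$.
\end{proposition}
\begin{proof}
Choose a projective resolution $\rho:Y\to P$ with a simple normal crossing divisor that contains the exceptional locus, the preimages of the supports of $H$, $\dv\vartheta$ and $\dv g$, and the ramification of $\alpha_0$. Put
\[
\widetilde X=\Spec_Y\bigoplus_{i\ge0}\OO(\lfloor i\rho^*H\rfloor)s^i,
\]
and let $Y'$ be the normalization of $Y$ in $K_0[u]/(u^q-g)$. The maps $\widetilde X\to X$ and $Y'\to P'$ are projective and birational. The preimage of $0$ under the first is the zero section $Y$. Give $\widetilde X$ and $Y'$ the crepant boundaries. By Proposition \ref{pst}(2), it suffices to prove that, for each $y\in Y$,
\begin{equation}\label{elocal}
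a\,\est(\widetilde X;y)=\sum_{y'\mapsto y}\est(Y';y').
\end{equation}

Choose formal coordinates at $y$ adapted to the divisor, with coordinate hyperplanes $E_1,\dots,E_{d-1}$. Put $L_0=\Z^{d-1}$, with basis $\mathsf e_i$. All units of $\wh\OO_{Y,y}$ are $q$-th powers. So we may write $g=y^\gamma$ with $\gamma\in L_0^\vee$, and $\alpha_0=[\beta_0]$. Put
\[
L'=\{v\in L_0:\gamma(v)\in q\Z\},\qquad r=[L_0:L'].
\]

There are $q/r$ points of $Y'$ over $y$. At each of them $Y'$ is formally toric, with lattice $L'$, cone $\langle\mathsf e_1,\dots,\mathsf e_{d-1}\rangle$ and form $\beta'=\beta_0|_{L'}$. By Lemma \ref{lproj}(3), its log discrepancy function sends $\mathsf e_i$ to $A_{P,\Delta_P}(E_i)$.

The variety $\widetilde X$ is formally toric at $y$, with lattice $L=L_0\oplus\Z$. Its cone is spanned by $v_0=(0,1)$ and the $v_{E_i}=(\mathsf e_i,h_{E_i})$. Its log discrepancy function is given by \eqref{edisc}. By Lemma \ref{lproj}(2), its form is
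\[
\beta\big((v,j),(v',j')\big)=\beta_0(v,v')+\frac{\gamma(v)j'-\gamma(v')j}q .
\]
Thus $(v,j)\in L_\beta$ if and only if $v\in L'$ and $\beta_0(v,-)=j\gamma/q$ on $L_0$. The annihilator of $L'$ in $\Hom(L_0,\Q/\Z)$ is cyclic of order $r$, generated by $\gamma/q$. So projection to $L_0$ gives an exact sequence
\[
0\longrightarrow\Z\,rv_0\longrightarrow L_\beta\longrightarrow L'_{\beta'}\longrightarrow0 .
\]
Comparing the volumes of the two simplices in Proposition \ref{pst}(3), we get
\[
\est(\widetilde X;y)=\frac{\est(Y';y')}{r\,A(v_0)}=\frac1a\cdot\frac qr\,\est(Y';y').
\]
This is \eqref{elocal}.
\end{proof}

\section{The McKay correspondence}\label{s6}
In this section we show that local conicality passes to the projectivized order, and we prove Theorem A.

\subsection{Conical germs}
Let $(C,\mm)$ be a complete local normal domain with residue field $\C$, and let $D$ be a reduced divisor. Call a derivation of $C$ an {\em Euler derivation} if it preserves $\mm$, is tangent to $D$ and has positive rational eigenvalues on $\mm/\mm^2$.

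A derivation preserving $\mm$ has a Jordan decomposition, computed on the quotients $C/\mm^j$. Its semisimple part is a derivation that preserves the same ideals. So $(C,D)$ is conical exactly when it has an Euler derivation.

\begin{lemma}\label{lcon}
\begin{enumerate}
\item If $(C,D)$ is conical and a finite group $G$ acts on it, then it has a $G$-invariant Euler derivation.
\item If $(C[[s]],D)$ is conical, then so is $(C,D)$.
\item If $(C,D)$ is conical and $C'\supseteq C$ is a finite normal local extension that is \'etale in codimension one outside $D$, then $C'$ with the preimage of $D$ is conical.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\mathfrak g\subseteq\mathfrak{gl}(\mm/\mm^2)$ be the image of the Lie algebra of derivations that preserve $\mm$ and are tangent to $D$. Write the image of an Euler derivation as $u+u'$, with $u$ in the radical of $\mathfrak g$ and $u'$ in a Levi subalgebra. On each composition factor of $\mm/\mm^2$, the element $u'$ is traceless and the radical acts by scalars. So the scalars of $u$ are positive and rational. The group $G$ preserves the radical and permutes the composition factors up to twist. Hence the $G$-average of $u$ also acts by positive rational scalars. Lift it to a derivation and average again.

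(2) Apply (1) to the involution $s\mapsto-s$. An invariant derivation preserves the ideal $(s)$, so it descends to $C$.

(3) A semisimple Euler derivation lifts to $C'$, since the ramification is tame and lies over $D$. The lift preserves the maximal ideal and is tangent to the preimage of $D$. A nonzero eigenvector of its semisimple part in the maximal ideal satisfies a homogeneous monic equation over $C$ whose constant term is nonzero and lies in $\mm$. So its eigenvalue is positive and rational.
\end{proof}

\subsection{Graded models}
\begin{proposition}\label{pmodel}
Let $R$ be a regular order with $(X,\Delta)$ locally conical, and let $x\in X$. Then $\wh R_x$ is the completion at the vertex of a graded regular order $R^{\rm gr}$ as in Section \ref{s5}, whose center and ramification divisor are locally conical.
\end{proposition}
\begin{proof}
Write $\wh Z_x=\wh{Z^{\rm gr}}$, and let $\xi$ be the derivation that defines the grading. Derivations of $R$, and derivations of $Z$ tangent to $\Delta$, form finite $Z$-modules whose formation commutes with completion. By Theorem B, $\xi$ extends to $\wh R_x$. Replace the extension by its semisimple part, and let $R^{\rm gr}$ be the span of the eigenvectors.

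Finitely many eigenvectors generate $\wh R_x$ over $\wh Z_x$. They then generate $R^{\rm gr}$ over $Z^{\rm gr}$. So $R^{\rm gr}$ is a $\C$-graded prime MCM algebra with center $Z^{\rm gr}$ and completion $\wh R_x$. Its degrees lie in finitely many cosets of $\Z$. Apply a $\Q$-linear retraction $\C\to\Q$ to the degrees and clear denominators to get a $\Z$-grading.

Tor groups between simple modules over the vertex can be computed over $\wh R_x$. So the minimal resolution \eqref{eres} has length $d$, and $R^{\rm gr}$ is regular.

By Artin approximation \cite{Ar}, the two pairs have a common \'etale neighborhood of $x$ and the vertex. So the graded pair is conical at all points near the vertex. By the $\Gm$-action, it is conical everywhere.
\end{proof}

\subsection{The induction}
\begin{proof}[Proof of Theorem A]
We use induction on $d$. For $d=0$ both sides equal 1. Both $\nu_R(x)$ and $e_R(x)$ depend only on $\wh R_x$, the latter by Proposition \ref{pst}(1). By Proposition \ref{pmodel}, we may assume that $R$ is graded and that $x$ is the vertex.

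We claim that $(P',\Delta_\AA)$ is locally conical. For $f\in Z_M$, put $X_1=\{f=1\}$. The action map $X_1\times\Gm\to X$ is \'etale. So $(X_1,\Delta|_{X_1})$ is locally conical by Lemma \ref{lcon}(2).

The open set $\{f\ne0\}\subset P$ is $X_1/\mu_M$. At each point of $X_1$, Lemma \ref{lcon}(1) gives an Euler derivation that is invariant under the stabilizer. It is tangent to $\Delta$ and to the fixed divisors of the stabilizer. The images of these divisors make up the support of $\Delta_P$. So $(P,\Delta_P)$ is locally conical. The claim now follows from Lemma \ref{lproj}(3) and Lemma \ref{lcon}(3).

By Lemma \ref{lproj}(1) and the induction hypothesis, $\nu_\AA=e_\AA$. Propositions \ref{pnu} and \ref{pe} then give
\[
a\,\nu_R(0)=\int_{P'}\nu_\AA\,d\chi=\int_{P'}e_\AA\,d\chi=a\,e_R(0).
\]
Finally, $a>0$ by \eqref{edisc}, because $(X,\Delta)$ is klt.
\end{proof}

\section{Applications}\label{s7}
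In this section we apply Theorem A to noncommutative resolutions, to Poisson trace orders and to a ramified order.

\subsection{Noncommutative crepant resolutions}
An NCCR of a normal Gorenstein affine variety is a regular order of the form $\End_Z(M)$ with $M$ reflexive. So $\Delta=0$ and $\alpha=0$.

\begin{proof}[Proof of the Corollary]
The simple $R$-modules over $x$ correspond to the isomorphism classes of indecomposable summands of $\wh M_x$. So the first statement is Theorem A with $n(y)=1$. Part (1) follows from Proposition \ref{pst}(2), and part (3) from Proposition \ref{pst}(3). For (2), the variety $V/G$ is locally conical, and $\C[V]\rtimes G$ is an NCCR whose simple modules over $0$ are the irreducible representations of $G$.
\end{proof}

Theorem A also obstructs existence: a locally conical variety with an NCCR has integral local stringy Euler numbers. For example, let $X$ be the Gorenstein cone over a Fano manifold $F$ for a polarization $H$ with $-K_F=aH$. Blowing up the vertex gives $\est=\chi(F)/a$. So the Pl\"ucker cone over $\mathrm{Gr}(k,n)$ has no NCCR unless $n$ divides $\binom nk$. Neither does the closure of the minimal nilpotent orbit of $E_8$, where $\est=240/29$.

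\subsection{Poisson trace orders}
Let $R$ be a regular order with a Poisson center for which the components of $\Delta$ are Poisson. Theorem B makes $R$ a Poisson trace order, without any need to realize it as a specialization. If $(X,\Delta)$ is locally conical, then Theorem A gives the number of irreducible representations over each symplectic core.

In two situations the Brauer class drops out of the formula.
\begin{enumerate}
\item Suppose that $\Delta=0$ and that $X$ has a small projective resolution $\pi:Y\to X$. Then $\alpha$ extends to $Y$ by purity, so $\nu_R(x)=\chi(\pi^{-1}(x))$.
\item A symplectic reflection algebra $H_{0,\mathbf c}$ is an NCCR of its center \cite{EG}. So $\nu(x)$ is Batyrev's stringy Euler number of the Calogero--Moser space at $x$, provided that this space is locally conical near $x$. Kaledin's conjecture \cite{Ka1} predicts that it always is.
\end{enumerate}

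\subsection{A ramified example}
In general the factor $n(y)^{-2}$ cannot be omitted. Let $R$ be generated by $x_1,x_2$, subject to the centrality of $x_1^2$, $x_2^2$ and $x_1x_2+x_2x_1$. This is a regular order with center $\C[z_1,z_2,z_3]$, with $\alpha=(z_1,\,z_2^2-z_1z_3)_2$, and with $\Delta$ equal to half the quadric cone.

Blow up the origin. The exceptional plane has log discrepancy $2$. The strict transform of the cone has log discrepancy $1/2$ and meets the plane in a conic. The local index is $2$ on the conic and $1$ on its complement, and these two sets have Euler characteristics $2$ and $1$. So
\[
e_R(0)=1\cdot\frac12+2\cdot\frac1{2^2\cdot2\cdot\frac12}=1 .
\]
This is the number of simple modules of the fiber at the origin, which is an exterior algebra. Without the Brauer class the sum would be $5/2$.

\end{document}
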